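\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ls}{\langle}
\newcommand{\rs}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\pd}{\partial}
\newcommand{\bsum}{\sideset{}{'}\sum}

\title{Hydrodynamic limit of condensing multi-species zero range processes beyond the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

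\begin{document}
\maketitle

\begin{abstract}
For condensing zero range processes (ZRPs), the hydrodynamic limit has been known only while the macroscopic profile is smooth and sub-critical. We consider symmetric nearest neighbour ZRPs with any number of species. We first extend the sub-critical result to all jump rates of at most linear growth. We then remove sub-criticality. For bounded rates satisfying a tail condition and, in dimension $d\ge2$, a matrix condition, all limit points of the empirical density solve a Stefan-type system for all times, provided the initial state puts no mass on sets of vanishing capacity. For the species-blind ZRP, which includes the one-species condensing ZRP, the solution is unique. This gives the hydrodynamic limit in every dimension, for all times and for arbitrary integrable profiles. Examples show that neither the tail condition nor the capacity condition can be omitted, and that sub-critical profiles can condense.
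\end{abstract}

\section{Introduction}

In this article we derive the macroscopic evolution of zero range processes (ZRPs) in which a condensate is present. In a ZRP with $n$ species, particles on the discrete torus $\T_N^d$ jump at rates that depend only on the contents of the departure site. For one species whose equilibrium states have all exponential moments, the diffusive limit follows from the entropy method \cite{GPV,KL}. For rates such as $g(k)=1+b/k$ with $b>2$, product equilibrium states exist only up to a finite critical density $\rho_c$, and the excess mass collects on few sites \cite{Evans,GSS}. The corresponding picture for two species is described in \cite{Gro}. The expected hydrodynamic equation is
\begin{equation}\label{PDE}
\pd_t\rho=\Delta\bar\Phi(\rho),\qquad \rho=(\rho_1,\dots,\rho_n),
\end{equation}
where $\bar\Phi$ extends the mean jump rate $\Phi$ to super-critical densities. For one species $\bar\Phi(\rho)=\Phi(\rho\wedge\rho_c)$, and \eqref{PDE} is a one-phase Stefan problem.

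Stamatakis \cite{Sta} proved this limit for one species and smooth sub-critical profiles, using the relative entropy method of Yau \cite{Yau}. Dirr, Stamatakis and Zimmer \cite[Theorem 3.2]{DSZ} treated two species. They assume bounded rates with regular tails and a continuous partition function. Their result holds as long as \eqref{PDE} has a positive sub-critical $C^{1,2+\theta}$ solution, and they leave open whether the sub-critical region is invariant. For general profiles and one species, Loulakis and Stamatakis \cite{LS} showed that limit points are generalized Young-measure-valued solutions. They obtain an equation for the density itself only under the assumption of a two-blocks estimate, and describe the closed hydrodynamic limit as an open problem. Other dynamical results concern different regimes, such as condensation at prescribed slow sites for increasing rates \cite{SX}, or the metastable motion of a two-species condensate on a fixed graph \cite{KimLee}.

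We improve the theorem of \cite{DSZ} in two ways. Theorem~\ref{Sub} removes its boundedness, tail and continuity assumptions. Theorem~\ref{Main}, our main result, removes the smoothness, the positivity and the sub-criticality of the profile, and the restriction on time, for a class of rates described in Section~\ref{Model}. It identifies all limit points as weak solutions of \eqref{PDE}. We prove uniqueness of these solutions for the species-blind ZRP and for a class of weakly coupled ZRPs, which gives a full law of large numbers. In particular, this settles the one-species problem for every bounded rate with a positive limit at infinity.

The obstruction in the condensed phase is the size of the piles that carry the condensate. If $d\ge3$, a macroscopic amount of mass fits into piles of $N^2$ particles. Such piles need a macroscopic time to evaporate, so they need not be in equilibrium with the surrounding fluid. Entropy bounds do not exclude them, and \eqref{PDE} can fail in their presence. We therefore assume that the initial state puts no mass on sets of vanishing capacity, and we prove that the dynamics preserves this property.

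The proof has three ingredients. An integration by parts formula, of the type that characterises canonical Gibbs measures \cite{Geo}, identifies the fluid phase without any equivalence of ensembles. A high-frequency part of the $H^{-1}$ norm controls the piles. Here we adapt the $H^{-1}$ method of Chang and Yau \cite{CY}, which was applied to an attractive ZRP and the Stefan problem by Gravner and Quastel \cite{GQ}, and to a ZRP on a fractal by Jara \cite{Jara}. Finally, a microscopic analogue of the div--curl lemma shows that the piles emit particles, on average, at the fugacity of the fluid. This determines where the condensate can sit and what its composition is.

Two questions remain open. For $d\ge2$ and $n\ge2$ we do not know whether the matrix condition \eqref{M} below can be dropped. We also do not prove uniqueness of weak solutions for general multi-species rates.

\paragraph{Plan of the paper} Section~\ref{Model} introduces the process, the notion of weak solution and the assumptions. The results are stated in Section~\ref{Results} and proved in Section~\ref{Proofs}.

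\section{The particle model}\label{Model}

Fix $n,d\ge1$. We write $e_i$ for the unit vectors of $\RR^n$ and $|v|=\sum_i|v_i|$. For $\psi,v\in\RR_+^n$ we set $\psi^v=\prod_i\psi_i^{v_i}$, with $0^0=1$. The integral of a function $h$ against a measure $p$ is denoted by $p(h)$, and $\HH(\cdot|\cdot)$ is the relative entropy.

A \emph{jump rate} is a function $g\colon\NN_0^n\to\RR_+^n$ with the following properties. First, $g_i(k)=0$ if and only if $k_i=0$, and $|g(k)|\le g^*|k|$ for some constant $g^*$. Second, there is a function $g!\colon\NN_0^n\to(0,\infty)$ with
\[
g!(0)=1,\qquad g!(k+e_i)=g_i(k+e_i)\,g!(k).
\]
Third, the partition function $Z(\psi)=\sum_k\psi^k/g!(k)$ is finite near the origin of $\RR_+^n$. For $n=2$ these properties follow from the standing assumptions of \cite{DSZ}; the second is their compatibility relation.

A configuration is a map $\eta\colon\T_N^d\to\NN_0^n$, and $\delta_x^i$ is the configuration with a single particle, of species $i$, at $x$. The diffusively rescaled ZRP $(\eta_t)$ has generator
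\[
L_NF(\eta)=N^2\sum_{i=1}^n\sum_{x}\sum_{y\sim x}g_i(\eta(x))\big[F(\eta-\delta^i_x+\delta_y^i)-F(\eta)\big].
\]
Its law at time $t$ is $\mu_t^N$. The empirical density $\pi^N=N^{-d}\sum_x\eta(x)\delta_{x/N}$ belongs to the space $\cM$ of $n$-tuples of finite non-negative measures on $\T^d$, which carries the weak topology. For functions on $\T_N^d$ we use
\[
\ls w,w'\rs=N^{-d}\sum_xw(x)w'(x),\qquad \nabla_{xy}w=N\big(w(x)-w(y)\big),\qquad \Delta_Nw(x)=-N\sum_{y\sim x}\nabla_{xy}w,
\]
and $\|w\|_1=\ls|w|,1\rs$. Inside these expressions, $g_i$ and $|\eta|$ stand for $x\mapsto g_i(\eta(x))$ and $x\mapsto|\eta(x)|$, and a function on $\T^d$ is evaluated at $x/N$.

For a fugacity $\psi$ in $\DD_Z=\{Z<\infty\}$ let
\[
\nu_\psi(k)=\frac{\psi^k}{Z(\psi)\,g!(k)},\qquad R(\psi)=\sum_kk\,\nu_\psi(k),
\]
and let $\DD_R$ be the set where $R$ is finite. The product measure $\nu_\psi^N$ is reversible. From $g_i(k+e_i)\nu_\psi(k+e_i)=\psi_i\nu_\psi(k)$ we get
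\begin{equation}\label{moments}
\nu_\psi(g_i)=\psi_i,\qquad \nu_\psi(k_jg_i)=\psi_i\big(R_j(\psi)+\delta_{ij}\big).
\end{equation}
In particular $\DD_Z$ is bounded if $g$ is bounded. Let $\DD^+$ be the interior of $\DD_Z\cap(0,\infty)^n$. As a function of $\log\psi$, $\log Z$ is smooth and strictly convex on $\log\DD^+$. Its gradient is $R$ and its Hessian is the covariance matrix of $\nu_\psi$. Hence $R$ is a diffeomorphism from $\DD^+$ onto the open set $\cS$ of positive \emph{sub-critical densities}. Its inverse is $\Phi$. We fix a reference point $a\in\DD^+$.

\subsection{Weak solutions}

For $\ph\in\RR_+^n$ define the cone
\[
\cN(\ph)=\{v\in\RR_+^n:\ \ph^v\ge\psi^v\text{ for all }\psi\in\DD_Z\}.
\]
It reduces to $\{0\}$ for $\ph\in\DD^+$. At a critical fugacity it consists of outer normals to $\log\DD_Z$, which are the possible compositions of the condensate. Suppose that
\begin{equation}\label{decomp}
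r=R(\ph)+v,\qquad \ph\in\DD_R,\quad v\in\cN(\ph).
\end{equation}
Since $\HH(\nu_\ph|\nu_\psi)>0$ for $\psi\ne\ph$, the function $\psi^{R(\ph)}/Z(\psi)$ has $\ph$ as its unique maximiser in $\DD_Z$. The same is then true of $\psi^r/Z(\psi)$. Thus $r$ has at most one decomposition \eqref{decomp}, and $\ph=\bar\Phi(r)$ is the extended mean jump rate of \cite{Gro,DSZ}.

A measure on $\T^d$ is \emph{diffuse} if it vanishes on sets of zero $H^1$-capacity. Absolutely continuous measures are diffuse, and so are all measures if $d=1$. We use the following standard facts \cite[Section 2.1]{FOT}. Each $w\in H^1(\T^d)$ has a quasi-continuous representative $\wt w$, unique up to a set of zero capacity. If continuous functions $w_j$ converge to $w$ in $H^1$, then a subsequence converges to $\wt w$ outside a set of zero capacity. If the $w_j$ are also uniformly bounded, it follows that
\begin{equation}\label{qc}
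\int w_j\,d\rho\to\int\wt w\,d\rho\qquad\text{for every finite diffuse measure }\rho.
\end{equation}
Mollifying $w$ shows that, outside a set of zero capacity, $\wt w$ lies in any closed convex set that contains the values of $w$.

Let $g$ be bounded. A pair $(\rho,\ph)\in\cM\times H^1(\T^d;\RR^n)$ is \emph{admissible} if $\rho$ is diffuse, $\ph\in\DD_R$ almost everywhere, and
\begin{equation}\label{adm}
\rho=R(\ph)\,du+m,\qquad m\in\cM,\qquad \frac{dm}{d|m|}\in\cN(\wt\ph)\quad|m|\text{-a.e.}
\end{equation}
We call $m$ the \emph{condensate}. By \eqref{decomp}, $\ph=\bar\Phi(\rho^{\rm ac})$, where $\rho^{\rm ac}$ is the density of the absolutely continuous part of $\rho$. In particular $\rho$ determines $\ph$. For one species, the last condition in \eqref{adm} says that $\wt\ph$ is critical on the condensate.

A continuous curve $\rho\colon[0,T]\to\cM$ is a \emph{weak solution} of \eqref{PDE} if there is $\ph\in L^2(0,T;H^1)$ such that $(\rho_t,\ph_t)$ is admissible for almost every $t$ and
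\begin{equation}\label{weak}
\rho_t(H)-\rho_0(H)=\int_0^t\!\int_{\T^d}\ph_s\,\Delta H\,du\,ds,\qquad t\le T,\quad H\in C^\infty(\T^d).
\end{equation}

\subsection{Assumptions in the condensed regime}

For bounded $g$, let $\Gamma$ be the compact set of limit points of $(k/|k|,g(k))$ as $|k|\to\infty$. The \emph{tail condition} is
\begin{equation}\label{Tail}
\gamma^v\ge\psi^v\qquad\text{for all }(v,\gamma)\in\Gamma,\ \psi\in\DD_Z.\tag{T}
\end{equation}
It holds whenever the rates have directional limits, that is, whenever $g_i(k)$ converges as $|k|\to\infty$ and $k/|k|\to v$, for every $v$ and every $i$ with $v_i>0$. To see this, take an increasing lattice path $k^j$ with $|k^j|=j$ and $k^j/j\to v$ that only uses directions $i$ with $v_i>0$. Then $g!(k^j)^{1/j}\to\gamma^v$, while $\psi^{k^j}\le Z(\psi)g!(k^j)$.

The \emph{matrix condition} asks for a symmetric matrix $A$ and a vector $\xi\in(0,\infty)^n$ such that $A-\xi\xi^{\sf T}$ is positive semi-definite and
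\begin{equation}\label{M}
v\cdot A(\gamma-\psi)\ge0\qquad\text{for all }(v,\gamma)\in\Gamma,\ \psi\in\DD_Z.\tag{M}
\end{equation}
For $n=1$, both conditions say that $\liminf_kg(k)$ is at least the radius of convergence of $Z$. Both conditions hold, with $A$ the identity, if
\begin{equation}\label{box}
g_i(k)\to c_i\in(0,\infty)\quad\text{as }k_i\to\infty,\text{ uniformly in the other coordinates.}
\end{equation}
Indeed, then $\DD_Z\subseteq\prod_i[0,c_i]$, and $\gamma_i=c_i$ whenever $v_i>0$.

We turn to the initial distributions. The sequence $\{\mu_0^N\}$ is \emph{associated with} $\rho_0\in\cM$ if $\pi^N\to\rho_0$ in probability under $\mu_0^N$. For $\lambda\ge1$ and $w\colon\T_N^d\to\RR_+$ put
\[
G=G_\lambda^N=(\lambda-\Delta_N)^{-1},\qquad\Theta_\lambda(w)=\ls w,1\wedge Gw\rs .
\]
We call $\{\mu_0^N\}$ \emph{diffuse} if
\begin{equation}\label{diffuse}
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\mu_0^N\big(\Theta_\lambda(|\eta|)>\delta\big)=0\qquad\text{for all }\delta>0.
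\end{equation}
In words, almost all particles sit at sites where the short-range potential $G|\eta|$ is small. We show after Lemma~\ref{Res} that a sequence associated with a profile is always diffuse if $d=1$. In any dimension it is diffuse if the occupation numbers are uniformly integrable:
\begin{equation}\label{UI}
\lim_{M\to\infty}\limsup_{N\to\infty}\int\big\||\eta|\one_{\{|\eta|>M\}}\big\|_1\,d\mu_0^N=0.
\end{equation}
Every integrable profile has such initial distributions, for instance independent Poisson variables whose means are the cell averages of the profile.

\subsection{The species-blind ZRP}

Let $\hat g$ be a bounded one-species jump rate. Denote its partition and density functions by $\hat Z$ and $\hat R$, and the radius of convergence of $\hat Z$ by $\hat\ph_c$. Let $\hat\rho_c=\hat R(\hat\ph_c-)$ and $\hat\Phi=\hat R^{-1}$. The \emph{species-blind} rate of \cite{DSZ} is $g_i(k)=\hat g(|k|)k_i/|k|$. For $n=1$ it is $\hat g$ itself. The multinomial theorem gives
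\[
Z(\psi)=\hat Z(|\psi|),\qquad R(\psi)=\hat R(|\psi|)\frac{\psi}{|\psi|},
\]
and \eqref{PDE} becomes
\begin{equation}\label{blindPDE}
\pd_t\rho_i=\Delta\Big(\frac{\rho_i}{|\rho|}\,\hat\Phi\big(|\rho|\wedge\hat\rho_c\big)\Big),\qquad i=1,\dots,n.
\end{equation}
The closure of $\DD_Z$ is the simplex $\{|\psi|\le\hat\ph_c\}$. For $|v|=1$, the function $\psi^v$ attains its maximum over this simplex only at $\psi=\hat\ph_cv$. The points of $\Gamma$ have the form $(v,cv)$, where $c$ is a limit point of $\hat g$. Hence \eqref{Tail} and \eqref{M} hold, with $A_{ij}=1$ for all $i,j$, as soon as
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\hat g(j)=\hat\ph_c .
\end{equation}
This is the case if $\hat g$ has a positive limit, for example if $\hat g(j)=1+bj^{-\alpha}$ with $b,\alpha>0$.

\section{Main Results}\label{Results}

The first result takes the place of the one-block and two-blocks estimates. Let $\Lambda_\ell=\{0,\dots,\ell-1\}^d$, and let $p_x^\ell(k)$ be the fraction of sites $y\in x+\Lambda_\ell$ with $\eta(y)=k$. For a probability measure $p$ on $\NN_0^n$ set
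\[
X^i_{kl}(p)=g_i(k+e_i)\,p(k+e_i)\,p(l)-g_i(l+e_i)\,p(k)\,p(l+e_i).
\]
These quantities vanish for $p=\nu_\psi$. Given $T>0$, we write $\bar\mu^N=T^{-1}\int_0^T\mu_t^N\,dt$.

\begin{theorem}[Block estimate]\label{Block}
Let $g$ be any jump rate, and suppose that $\HH(\mu_0^N|\nu_a^N)\le C_0N^d$. For all $i,k,l$ there is a constant $C$ such that, for $1\le\ell\le N$,
\[
\frac1{N^d}\sum_x\int X^i_{kl}(p_x^\ell)^2\,d\bar\mu^N\le C\Big(\frac1{\ell^d}+\frac\ell N\Big).
\]
\end{theorem}

This leads to the sub-critical hydrodynamic limit with no further assumption on the rates. For a profile $\ph$, let $\nu^N_{\ph(\cdot)}$ be the product measure with marginals $\nu_{\ph(x/N)}$.

\begin{theorem}[Sub-critical hydrodynamic limit]\label{Sub}
Let $g$ be any jump rate. Let $\rho\in C^{1,2}([0,T]\times\T^d;\cS)$ solve $\pd_t\rho=\Delta\Phi(\rho)$, and put $\ph=\Phi(\rho)$. If $\HH(\mu_0^N|\nu^N_{\ph_0(\cdot)})=o(N^d)$, then
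\[
\sup_{t\le T}\HH(\mu_t^N|\nu^N_{\ph_t(\cdot)})=o(N^d).
\]
\end{theorem}

The next theorem allows condensation, both initially and at later times.

\begin{theorem}[Hydrodynamic limit with condensation]\label{Main}
Let $g$ be a bounded jump rate satisfying \eqref{Tail}. If $d\ge2$, assume also \eqref{M}. Let $\{\mu_0^N\}$ be diffuse and associated with $\rho_0\in\cM$. Then, for every $T>0$, the laws of $(\pi_t^N)_{t\le T}$ are tight in $D([0,T];\cM)$, and every limit point $Q$ is concentrated on weak solutions of \eqref{PDE} starting from $\rho_0$. Moreover,
\begin{equation}\label{energy}
\EE_Q\int_0^T\|\nabla\ph_t\|_{L^2}^2\,dt\le C,
\end{equation}
where $C$ does not depend on $T$.
\end{theorem}

No entropy assumption is made. For $d=1$ the initial distributions only need to be associated with a finite measure. The initial distributions of Theorem~\ref{Sub} satisfy \eqref{UI}, by the entropy inequality, so for these rates Theorem~\ref{Main} continues the evolution beyond the lifetime of the classical solution.

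\begin{theorem}[Uniqueness]\label{Uniq}
Let $g$ be bounded, and assume one of the following:
\begin{itemize}
\item[(a)] $g$ is species-blind;
\item[(b)] the closure of $\DD_Z$ is a box $\prod_i[0,c_i]$, and $(R(\psi)-R(\psi'))\cdot(\psi-\psi')\ge0$ for all $\psi,\psi'\in\DD_R$.
\end{itemize}
Then \eqref{PDE} has at most one weak solution for each $\rho_0\in\cM$.
\end{theorem}

\begin{cor}\label{Cor}
Let $d,n\ge1$. Let $g$ be a bounded jump rate that either is species-blind and satisfies \eqref{liminf}, or satisfies \eqref{box} and (b). Let $\{\mu_0^N\}$ be diffuse and associated with $\rho_0\in\cM$. Then \eqref{PDE} has a unique weak solution $\rho$ on $[0,\infty)$ starting from $\rho_0$. For all $T>0$, all $H\in C(\T^d)$ and all bounded $h\colon\NN_0^n\to\RR$,
\[
\sup_{t\le T}|\pi_t^N(H)-\rho_t(H)|+\int_0^T\Big|\ls h(\eta_t),H\rs-\int_{\T^d}H\,\nu_{\ph_t(u)}(h)\,du\Big|\,dt\longrightarrow0
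\]
in probability.
\end{cor}

The second term says that the fluid is in local equilibrium. The condensate is therefore carried by sites with diverging occupation numbers. If the profile is bounded, the species-blind solution is a bounded function solving \eqref{blindPDE}. Indeed, vanishing viscosity yields a bounded weak solution of the scalar equation for the total density, and this coincides with $|\rho_t|$ by Theorem~\ref{Uniq} for $n=1$.

Our last result concerns the role of the assumptions. Take $n=2$, a smooth profile $\rho_0\colon\T^d\to\cS$ and integers $M_N\to\infty$ with $M_N=o(N^d)$. Let $\mu^N[\rho_0,M_N]$ be the product measure under which $\eta(x)=M_Ne_i$ with probability $\rho_{0,i}(x/N)/M_N$, for $i=1,2$, and $\eta(x)=0$ otherwise. These measures are associated with $\rho_0$. All rates below are condensing and satisfy the hypotheses of \cite[Theorem 3.2]{DSZ}.

\begin{prop}\label{Ex}
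\begin{itemize}
\item[(i)] \emph{Condition \eqref{Tail} cannot be omitted.} There is a bounded species-blind rate with $\hat g!(j)^{1/j}\to1$ for which, in every dimension, the conclusion of Theorem~\ref{Main} fails for some diffuse initial distributions.
\item[(ii)] \emph{The critical pile size is $N^2$.} Let $d\ge3$, and consider the species-blind rate with $\hat g(j)=1+b/j$, $b>2$. If $M_N=o(N^2)$, then $\mu^N[\rho_0,M_N]$ is diffuse. For every $c>0$ there is a $\rho_0$ for which the conclusion of Theorem~\ref{Main} fails for $\mu^N[\rho_0,\lceil cN^2\rceil]$.
\item[(iii)] \emph{The sub-critical region need not be invariant.} There are a two-species rate satisfying \eqref{box} and (b) and a smooth $\rho_0\colon\T^d\to\cS$ whose solution has a non-zero condensate at all times outside a set of finite Lebesgue measure.
\end{itemize}
\end{prop}

\section{Proofs}\label{Proofs}

\subsection{Proof of Theorem~\ref{Block}}

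In this subsection $\EE$ is the expectation under $\bar\mu^N$. Let $f=d\bar\mu^N/d\nu_a^N$, and for any two sites put
\[
D_{xy}=\sum_ia_i\int\Big(\sqrt{f(\eta+\delta_x^i)}-\sqrt{f(\eta+\delta_y^i)}\Big)^2d\nu_a^N .
\]
Since $g_i(k+e_i)\nu_a(k+e_i)=a_i\nu_a(k)$, the Dirichlet form of $\sqrt f$ for $L_N$ equals $\frac12N^2\sum_x\sum_{y\sim x}D_{xy}$. By the entropy production bound and convexity \cite[Section 5.2]{KL}, it is at most $C_0N^d/(2T)$. The function $\sqrt{D_{xy}}$ satisfies the triangle inequality. Summing along translates of a shortest path, we obtain
\begin{equation}\label{path}
\frac1{N^d}\sum_xD_{x,x+z}\le\frac{C_0}T\,\frac{|z|^2}{N^2},\qquad z\in\mathbb Z^d.
\end{equation}

For a bounded function $h$ of the configuration, the same identity for $\nu_a$ gives
\[
\EE\big[g_i(\eta(x))h(\eta-\delta_x^i)\big]=a_i\int h(\eta)f(\eta+\delta_x^i)\,d\nu_a^N .
\]
Subtract the corresponding formula for $y$, factor the difference of the two values of $f$ as a difference of squares, and apply the Cauchy--Schwarz inequality. This yields the \emph{integration by parts inequality}
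\begin{multline}\label{IBP}
\Big|\EE\big[g_i(\eta(x))h(\eta-\delta_x^i)-g_i(\eta(y))h(\eta-\delta_y^i)\big]\Big|^2\\
\le2D_{xy}\,\EE\big[g_i(\eta(x))h(\eta-\delta_x^i)^2+g_i(\eta(y))h(\eta-\delta_y^i)^2\big].
\end{multline}

Now let $X=X_{kl}^i(p_x^\ell)$. It is bounded, and it changes by $O(\ell^{-d})$ when a particle is removed. We have $X=\ell^{-2d}\sum_{y,z\in x+\Lambda_\ell}X_{yz}$, where
\[
X_{yz}=g_i(\eta(y))\one_{\{\eta(y)=k+e_i,\ \eta(z)=l\}}-g_i(\eta(z))\one_{\{\eta(y)=k,\ \eta(z)=l+e_i\}} .
\]
For $y\ne z$ we apply \eqref{IBP} with $h=X\one_{\{\eta(y)=k,\ \eta(z)=l\}}$ and find
\[
\EE[XX_{yz}]\le C\big(\ell^{-d}+\sqrt{D_{yz}}\big).
\]
The terms with $y=z$ contribute $O(\ell^{-d})$ to $\EE X^2$. Averaging over $x,y,z$ and using \eqref{path} proves the theorem.\qed

\subsection{Proof of Theorem~\ref{Sub}}

Choose a compact neighbourhood $\mathcal C\subset\DD^+$ of the range of $\ph$, and $\theta>0$ such that $\nu_\psi(e^{2\theta|k|})$ is bounded on $\mathcal C$. Then
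\[
\ee_M=\sup_{\psi\in\mathcal C}\nu_\psi\big(e^{\theta|k|}\one_{\{|k|>M\}}\big)\to0\qquad\text{as }M\to\infty.
\]
By the entropy inequality, the expected number of particles is $O(N^d)$, and it is conserved. The logarithm of $d\nu^N_{\ph_t(\cdot)}/d\nu_a^N$ is bounded in absolute value by $CN^d(1+\|\eta\|_1)$. Hence $\HH(\mu_0^N|\nu_a^N)=O(N^d)$, so Theorem~\ref{Block} applies, and $H_N(t)=N^{-d}\HH(\mu_t^N|\nu^N_{\ph_t(\cdot)})$ is bounded on $[0,T]$.

Yau's inequality \cite[Lemma 6.1.4]{KL} states that the time derivative of $\HH(\mu_t^N|\nu^N_{\ph_t(\cdot)})$ is at most $\int(L_Nf_t-\pd_tf_t)/f_t\,d\mu_t^N$, where $f_t=d\nu^N_{\ph_t(\cdot)}/d\nu_a^N$. A direct computation gives
\[
\frac{L_Nf_t}{f_t}=\sum_{x,i}\frac{\Delta_N\ph_i}{\ph_i}\,(g_i-\ph_i),\qquad
\frac{\pd_tf_t}{f_t}=\sum_x\pd_t\log\ph\cdot(\eta(x)-\rho),
\]
where we used $\sum_x\Delta_N\ph_i=0$. With all coefficients evaluated at $(t,u)$, set
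\[
\Psi_{t,u}(k)=\sum_i\frac{\Delta\ph_i}{\ph_i}\big(g_i(k)-\ph_i\big)-\pd_t\log\ph\cdot(k-\rho).
\]
Take $\ell=\lfloor\sqrt N\rfloor$. The coefficients are uniformly continuous and $|\Psi_{t,u}(k)|\le C(1+|k|)$. Therefore, uniformly in $t\le T$,
\begin{equation}\label{yau}
H_N(t)\le\int_0^t\!\int\frac1{N^d}\sum_xp_x^\ell(\Psi_{s,x/N})\,d\mu_s^N\,ds+o(1).
\end{equation}
By \eqref{moments}, $\nu_\psi(\Psi_{t,u})$ vanishes at $\psi=\ph(t,u)$. Its gradient in $\log\psi$ at this point is
\[
\Delta\ph-{\rm Cov}(\nu_\ph)\,\pd_t\log\ph=\Delta\ph-\pd_t\rho=0 .
\]
Thus $|\nu_\psi(\Psi_{t,u})|\le C|\psi-\ph(t,u)|^2$ for $\psi\in\mathcal C$.

Let $L=\theta^{-1}\log\sup_{\mathcal C}\nu_\psi(e^{\theta|k|})$. For a probability measure $p$ with finite mean define
\begin{gather*}
S(p)=\sum_{|k|\le1}\big(p(k)-\nu_{\ph(t,u)}(k)\big)^2,\qquad X_M(p)=\sum_i\sum_{|k|<M}|X^i_{k0}(p)|,\\
J_{t,u}(p)=S(p)+\big(p(|k|)-L\big)^++p\big(|k|\one_{\{|k|>M\}}\big).
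\end{gather*}
We claim that
\begin{equation}\label{claim}
|p(\Psi_{t,u})|\le CJ_{t,u}(p)+C\ee_M+C_MX_M(p),
\end{equation}
where $C$ does not depend on $M$. Fix a small $\delta>0$. If $S(p)\ge\delta$, then \eqref{claim} follows from $|p(\Psi_{t,u})|\le C(1+L)+C(p(|k|)-L)^+$. If $S(p)<\delta$, then $p(0)$ is bounded below, and the vector $\psi_i=g_i(e_i)p(e_i)/p(0)$ satisfies $\psi\in\mathcal C$ and $|\psi-\ph(t,u)|^2\le CS(p)$. Since
\[
X^i_{k0}(p)=p(0)\big[g_i(k+e_i)p(k+e_i)-\psi_ip(k)\big],
\]
induction on $|k|$ gives $|p(k)-p(0)Z(\psi)\nu_\psi(k)|\le C_MX_M(p)$ for $|k|\le M$. Consequently
\[
|p(\Psi_{t,u})|\le Z(\psi)\big(|\nu_\psi(\Psi_{t,u})|+C\ee_M\big)+C_MX_M(p)+Cp\big(|k|\one_{\{|k|>M\}}\big),
\]
which proves \eqref{claim}.

We now bound exponential moments under $\nu^N_{\ph_t(\cdot)}$, for $p=p^\ell_x$ and $u=x/N$. By Hoeffding's inequality, $\exp\{\ell^d(p(k)-\EE p(k))^2\}$ has expectation at most $3$, and $\EE p(k)=\nu_{\ph(t,u)}(k)+o(1)$ uniformly. By the choice of $L$, $\exp\{\theta\ell^d(p(|k|)-L)^+\}$ has expectation at most $2$. Finally, $\exp\{\theta\ell^dp(|k|\one_{\{|k|>M\}})\}$ has expectation at most $(1+\ee_M)^{\ell^d}$. With $\gamma_0=(\theta\wedge\frac12)/(n+3)$, H\"older's inequality gives
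\[
\ell^{-d}\log\int e^{\gamma_0\ell^dJ_{t,x/N}(p_x^\ell)}\,d\nu^N_{\ph_t(\cdot)}\le\ee_M+o(1).
\]
Each site lies in $\ell^d$ of the boxes $x+\Lambda_\ell$. For a product measure and functions $Y_x$ depending only on these boxes, the generalized H\"older inequality \cite{Fin} states that $\log\EE e^{\sum_xY_x}\le\ell^{-d}\sum_x\log\EE e^{\ell^dY_x}$. The entropy inequality now yields
\[
\int\frac1{N^d}\sum_xJ_{t,x/N}(p_x^\ell)\,d\mu_t^N\le\gamma_0^{-1}\big(H_N(t)+\ee_M+o(1)\big).
\]
We insert this and \eqref{claim} into \eqref{yau}. The term with $X_M$ is $o(1)$ by Theorem~\ref{Block}. We obtain $H_N(t)\le C\int_0^tH_N(s)\,ds+C\ee_M+o(1)$. Gronwall's inequality, followed by $N\to\infty$ and $M\to\infty$, completes the proof.\qed

\subsection{Proof of Theorem~\ref{Main}}

Fix $K>|\rho_0|(\T^d)$. Conditioning $\mu_0^N$ on $\{\|\eta\|_1\le K\}$ changes the law of the process by $o(1)$ in total variation, so we assume that $\|\eta\|_1\le K$. Since $g$ is bounded, $-\log\nu_a(k)\le C(1+|k|)$. Hence $\HH(\mu_0^N|\nu_a^N)\le C_0N^d$, with $C_0$ independent of $T$. Also $\Theta_\lambda(|\eta|)\le K$, so \eqref{diffuse} holds in expectation.

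For smooth $H$, the process
\begin{equation}\label{mart}
\ls\eta_{t,i},H\rs-\ls\eta_{0,i},H\rs-\int_0^t\ls g_i(\eta_s),\Delta_NH\rs\,ds
\end{equation}
is a martingale with variance $O(N^{-d})$, and the integrand is bounded. This gives tightness, and limit points are supported on continuous paths starting from $\rho_0$. Fix a subsequence along which the laws converge to $Q$.

Most of the proof concerns a single configuration $\eta$ with law $\bar\mu^N$, and $\EE$ denotes the corresponding expectation. Put $p_k^N(u)=\one_{\{\eta(\lfloor Nu\rfloor)=k\}}$. The pair $(\pi^N,(p_k^N)_k)$ takes values in a compact metrisable space if each $p_k^N$ is given the weak-$*$ topology of $L^\infty(\T^d)$. We pass to a further subsequence and use Skorokhod's representation. Then this pair converges almost surely to a limit $(\rho,(p_k)_k)$. From now on $N\to\infty$ along this subsequence, and $\lambda\to\infty$ along the integers.

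At most a fraction $K/M$ of the sites hold more than $M$ particles. Hence, for every bounded $h$,
\begin{equation}\label{weakstar}
h\big(\eta(\lfloor N\cdot\rfloor)\big)\longrightarrow\sum_kh(k)p_k\qquad\text{weakly-$*$}.
\end{equation}
In particular $\sum_kp_k=1$. By truncation, $\sum_kk\,p_k\,du\le\rho$. We set $\ph=\sum_kg(k)p_k$.

\begin{lemma}[The fluid]\label{Fluid}
Almost surely, $\ph(u)\in\DD_R$ and $p_k(u)=\nu_{\ph(u)}(k)$ for almost every $u$, and $m=\rho-R(\ph)\,du$ is non-negative. Moreover $\EE\|\nabla\ph\|_{L^2}^2\le C/T$, with $C$ independent of $T$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{Block} with $\ell=\lfloor\ee N\rfloor$, and let $N\to\infty$ and then $\ee\to0$. By Lebesgue's differentiation theorem, $X^i_{kl}(p(u))=0$ for almost every $u$. Summing over $l$ gives $g_i(k+e_i)p_{k+e_i}=\ph_ip_k$, so $p_k=p_0\ph^k/g!(k)$. Since $\sum_kp_k=1$ and $\sum_kk\,p_k\,du\le\rho$, the first assertions follow.

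For the energy bound fix $x,z$ and put
\[
X=\ell^{-d}\sum_{y\in x+\Lambda_\ell}\big[g_i(\eta(y+z))-g_i(\eta(y))\big].
\]
Removing a particle changes $X$ by $O(\ell^{-d})$. So \eqref{IBP} with $h=X$ gives
\[
\EE\big[X\big(g_i(\eta(y+z))-g_i(\eta(y))\big)\big]\le C\ell^{-d}+C\sqrt{D_{y,y+z}}\,\big(\EE X^2+\ell^{-2d}\big)^{1/2}.
\]
Averaging over $y$ and using Young's inequality, we get $\EE X^2\le C\ell^{-d}(1+\sum_{y\in x+\Lambda_\ell}D_{y,y+z})$. Now average over $x$, use \eqref{path}, and take $\ell=\lfloor\ee N\rfloor$ and $z=\lfloor Nu'\rfloor$. Letting $N\to\infty$ and then $\ee\to0$ gives $\EE\|\ph(\cdot+u')-\ph\|_{L^2}^2\le C|u'|^2/T$. Parseval's identity and Fatou's lemma finish the proof.
\end{proof}

We need some facts about the resolvent $G=G_\lambda^N$. Write $\sum'$ for $N^{-d}\sum_x\sum_{y\sim x}$, and set
\[
\cE_\lambda(w,w')=\lambda\ls w,w'\rs+\frac12\bsum\nabla_{xy}w\,\nabla_{xy}w',\qquad\cE_\lambda(w)=\cE_\lambda(w,w),\qquad\|w\|_{-1}^2=\ls w,Gw\rs .
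\]
Then $\cE_\lambda(Gw,w')=\ls w,w'\rs$. The matrix $\lambda G$ is symmetric and stochastic. Let $G_0$ be the diagonal entry of $G$, and $G_1$ the entry between neighbouring sites. All entries lie in $[0,G_0]$. On $\T^d$ we write $P_\lambda=\lambda(\lambda-\Delta)^{-1}$.

\begin{lemma}\label{Res}
\begin{itemize}
\item[(i)] $2dN^2(G_0-G_1)=1-\lambda G_0$ and $G_0\le C/(N\sqrt\lambda)$. If $d\ge3$, then $G_0\le C/N^2$.
\item[(ii)] If the functions $w^N(\lfloor N\cdot\rfloor)$ are uniformly bounded and converge weakly-$*$ to $w$, then $P_\lambda w$ is continuous and $\max_x|\lambda Gw^N(x)-P_\lambda w(x/N)|\to0$.
\item[(iii)] For $w\ge0$, any $\sigma$ and $0\le\chi\le1$,
\begin{equation}\label{split}
\ls w,\chi\rs\le\|\sigma\|_1+\|w-\sigma\|_{-1}\cE_\lambda(\chi)^{1/2},\qquad\Theta_\lambda(w)\le2\|\sigma\|_1+\|w-\sigma\|_{-1}^2 .
\end{equation}
For $\sigma=w\one_{\{Gw>1\}}$ one has $\|\sigma\|_1+\|w-\sigma\|_{-1}^2\le\Theta_\lambda(w)$.
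\end{itemize}
\end{lemma}

\begin{proof}
(i) The identity is the resolvent equation on the diagonal. The eigenvalues of $-\Delta_N$ are
\[
\lambda_q=4N^2\sum_j\sin^2(\pi q_j/N)\ge16\sum_jq_j^2,\qquad q\in\mathbb Z^d\cap(-N/2,N/2]^d,
\]
and $G_0=N^{-d}\sum_q(\lambda+\lambda_q)^{-1}$. This gives the bound for $d\ge3$. Keeping only $q_1$ in the denominator gives the general bound.

(ii) Write $\lambda G=\int_0^\infty\lambda e^{-\lambda s}e^{s\Delta_N}ds$. For each $s>0$, the Fourier series of $e^{s\Delta_N}w^N$ converges term by term to that of $e^{s\Delta}w$, and its terms are dominated by $C\exp(-16s\sum_jq_j^2)$. The convergence is therefore uniform in space. Dominated convergence in $s$ proves the claim.

(iii) The first inequality follows from $\ls w-\sigma,\chi\rs=\cE_\lambda(G(w-\sigma),\chi)$ and the Cauchy--Schwarz inequality. For $\chi=1\wedge Gw$ we have $\cE_\lambda(\chi)\le\cE_\lambda(Gw,\chi)=\Theta_\lambda(w)$, which gives the second. For the last assertion use $0\le G(w-\sigma)\le Gw$.
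\end{proof}

If $d=1$, then $G|\eta|\le KNG_0$, and so
\begin{equation}\label{d1}
\Theta_\lambda(|\eta|)\le CK^2/\sqrt\lambda
\end{equation}
for every configuration with $\|\eta\|_1\le K$. In any dimension, \eqref{split} with $\sigma=|\eta|\one_{\{|\eta|>M\}}$ gives $\Theta_\lambda(|\eta|)\le2\|\sigma\|_1+M^2/\lambda$. These bounds prove the two criteria for diffuseness stated in Section~\ref{Model}.

The next lemma is the only place where \eqref{M} is used. We abbreviate $\Theta=\Theta_\lambda(|\eta|)$.

\begin{lemma}[Diffuseness is preserved]\label{Prop}
We have $\lim_{\lambda\to\infty}\limsup_{N\to\infty}\EE\,\Theta=0$, and $\rho$ is almost surely diffuse.
\end{lemma}

\begin{proof}
For $d=1$ the first claim is \eqref{d1}. So assume \eqref{M}. Multiplying $A$ by a constant, we may suppose that $\xi_i\ge1$ for all $i$. Define
\[
\mathcal R=\sum_{i,j}A_{ij}\ls\eta_j,g_i-\lambda Gg_i\rs-\sum_iA_{ii}\ls g_i,1\rs .
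\]
This quantity is bounded uniformly in $N$ and $\lambda$. We first show that its negative part satisfies
\begin{equation}\label{Rneg}
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\EE\,\mathcal R^-=0 .
\end{equation}
Let $\DD^c$ be the closed convex hull of $\DD_Z$. By \eqref{M} and compactness, there are $\ee_M\to0$ such that
\[
k\cdot A(g(k)-\psi)\ge-\ee_M|k|\qquad\text{for }|k|>M,\ \psi\in\DD^c.
\]
By Lemma~\ref{Res}(ii), $\lambda Gg$ converges uniformly to $P_\lambda\ph$, which takes values in $\DD^c$ by Lemma~\ref{Fluid}. Hence the sites with $|\eta(x)|>M$ contribute at least $-K\ee_M-o(1)$ to the first sum in $\mathcal R$. For the other sites we use \eqref{weakstar}. Since $P_\lambda\ph\to\ph$ in $L^1$, we obtain almost surely
\[
\liminf_{\lambda\to\infty}\liminf_{N\to\infty}\mathcal R\ge-K\ee_M+\int\nu_\ph\big(\one_{\{|k|\le M\}}\,k\cdot A(g(k)-\ph)\big)\,du-\sum_iA_{ii}\int\ph_i\,du .
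\]
As $M\to\infty$, the right-hand side tends to zero by \eqref{moments} and dominated convergence, because $R(\ph)$ is integrable. Fatou's lemma gives \eqref{Rneg}.

Now consider the process. Let $\zeta=\eta_0\one_{\{G|\eta_0|>1\}}$ consist of the particles that start at high potential. We keep $\zeta$ fixed in time and set
\[
Y(\eta)=\sum_{i,j}A_{ij}\ls\eta_i-\zeta_i,G(\eta_j-\zeta_j)\rs .
\]
By Lemma~\ref{Res}(iii) and the positivity of the entries of $G$,
\[
\|\zeta\|_1+Y(\eta_0)\le C\,\Theta_\lambda(|\eta_0|).
\]
Since $A\ge\xi\xi^{\sf T}$, we have $Y(\eta)\ge\|\xi\cdot(\eta-\zeta)\|_{-1}^2$. So \eqref{split} gives, for every $\eta$,
\[
\Theta_\lambda(|\eta|)\le\Theta_\lambda(\xi\cdot\eta)\le C\|\zeta\|_1+Y(\eta).
\]
A jump of species $i$ from $x$ to $y$ changes $N^dY$ by
\[
2\sum_jA_{ij}\big[G(\eta_j-\zeta_j)(y)-G(\eta_j-\zeta_j)(x)\big]+2A_{ii}(G_0-G_1).
\]
Using $\Delta_NG=\lambda G-I$ and Lemma~\ref{Res}(i), we find
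\begin{align*}
L_NY&=-2\sum_{i,j}A_{ij}\ls\eta_j-\zeta_j,g_i-\lambda Gg_i\rs+2(1-\lambda G_0)\sum_iA_{ii}\ls g_i,1\rs\\
&\le2\mathcal R^-+C\|\zeta\|_1 .
\end{align*}
Dynkin's formula, applied conditionally on $\eta_0$, now yields
\[
\sup_{t\le T}\int\Theta\,d\mu_t^N\le C(1+T)\int\Theta\,d\mu_0^N+2T\,\EE\,\mathcal R^- .
\]
The first claim follows from \eqref{diffuse} and \eqref{Rneg}.

For the second claim, put $\vartheta_\lambda=\liminf_N\Theta$. By Fatou's lemma, $\inf_\lambda\vartheta_\lambda=0$ almost surely. Lemma~\ref{Res}(iii) gives $\ls|\eta|,\chi\rs\le\Theta+(\Theta\,\cE_\lambda(\chi))^{1/2}$. In the limit, for all smooth $\chi$ with $0\le\chi\le1$,
\[
\int\chi\,d|\rho|\le\vartheta_\lambda+\sqrt{\lambda\vartheta_\lambda}\,\|\chi\|_{H^1}.
\]
Hence a compact set of zero capacity has $|\rho|$-measure at most $\vartheta_\lambda$, for every $\lambda$. By inner regularity, $\rho$ is diffuse.
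\end{proof}

Call $F$ a \emph{cylinder function} if it is a bounded Lipschitz function of finitely many variables of the form $\ls\eta_j,H'\rs$ and $\ls g_j,H'\rs$, with $H'$ smooth. It changes by $O(N^{-d})$ when a particle is removed. It converges almost surely to a function of $(\rho,\ph)$, which we also denote by $F$.

\begin{lemma}[Product formula]\label{Prod}
For every cylinder function $F$, every smooth $H$ and every $i$,
\[
\lim_{N\to\infty}\EE\big[F\ls\eta_ig_i-g_i,H\rs\big]=\EE\Big[F\int H\wt\ph_i\,d\rho_i\Big].
\]
\end{lemma}

\begin{proof}
Put $W=G\eta_i$, $U=1-e^{-W}$ and $V=HU$. We evaluate $\EE[F\ls g_i,\Delta_NV\rs]$ in two ways. Constants do not depend on $N$ or $\lambda$, and we use $\Theta\le K$ freely. The function $1-e^{-s}$ is increasing, $1$-Lipschitz and at most $1\wedge s$ on $\RR_+$. Therefore
\begin{equation}\label{Uen}
\cE_\lambda(U)\le\cE_\lambda(U,W)=\ls\eta_i,U\rs\le\Theta,\qquad\bsum|\nabla_{xy}V|^2\le C\Theta .
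\end{equation}

\emph{First evaluation.} By concavity, $B=e^{-W}\Delta_NW-\Delta_NU$ is non-negative. Since $\Delta_NW=\lambda W-\eta_i$,
\[
\|B\|_1=\ls e^{-W},\Delta_NW\rs=-\ls U,\Delta_NW\rs\le\Theta .
\]
Also $\lambda\ls U,W\rs\le\cE_\lambda(U,W)$, so $\|U\Delta_NW\|_1\le\ls U,\lambda W+\eta_i\rs\le2\Theta$. Hence $\|\Delta_NU-\Delta_NW\|_1\le3\Theta$. The discrete product rule and \eqref{Uen} give $\|\Delta_NV-H\Delta_NU\|_1\le C\sqrt\Theta$. Thus
\begin{equation}\label{first}
\ls g_i,\Delta_NV\rs=\ls\eta_i,\lambda G(Hg_i)\rs-\ls\eta_ig_i,H\rs+O(\sqrt\Theta).
\end{equation}

\emph{Second evaluation.} Let $V^x$ be the function $V$ for the configuration $\eta-\delta_x^i$. Then $V-V^x=He^{-W}(e^{G(\cdot,x)}-1)$. This formula also defines $V^x$ when $\eta_i(x)=0$; such terms are multiplied by $g_i(\eta(x))=0$ below. For $y\sim x$,
\begin{align*}
N\nabla_{xy}(V-V^x)&=N^2\big(e^{G_0}-e^{G_1}\big)H(x)e^{-W(x)}+N\big(e^{G_1}-1\big)\nabla_{xy}\big(He^{-W}\big)\\
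&=:\frac{H(x)}{2d}+r_{xy}.
\end{align*}
By Lemma~\ref{Res}(i), $N^2(e^{G_0}-e^{G_1})$ is bounded and tends to $1/(2d)$ as $N\to\infty$, while $N(e^{G_1}-1)\le C/\sqrt\lambda$. Therefore
\[
|r_{xy}|\le CU(x)+C\lambda^{-1/2}\big(1+|\nabla_{xy}U|\big)+o(1).
\]
Together with \eqref{Uen}, this gives
\begin{equation}\label{rest}
\bsum|r_{xy}|\le C\big(\sqrt\Theta+\lambda^{-1/2}\big)+o(1),\qquad\bsum|\nabla_{xy}V^x|^2\le C\big(\Theta+N^{-2}\big).
\end{equation}
Set $h_{xy}=F\,\nabla_{xy}V$, so that
\[
F\ls g_i,\Delta_NV\rs=-N\bsum g_i(\eta(x))\,h_{xy}(\eta).
\]
We write $h_{xy}(\eta)$ as $h_{xy}(\eta-\delta_x^i)$ plus an increment. Since $h_{yx}=-h_{xy}$, the terms for $(x,y)$ and $(y,x)$ combine into the expression on the left of \eqref{IBP}. By \eqref{IBP}, \eqref{path} and \eqref{rest},
\begin{align*}
N\Big|\bsum\EE\big[g_i(\eta(x))h_{xy}(\eta-\delta_x^i)\big]\Big|&\le C\Big(N^2\bsum D_{xy}\Big)^{1/2}\Big(\EE\bsum|\nabla_{xy}V^x|^2\Big)^{1/2}\\
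&\le C\big(\EE\,\Theta+N^{-2}\big)^{1/2}.
\end{align*}
The increment satisfies
\[
N\big[h_{xy}(\eta)-h_{xy}(\eta-\delta_x^i)\big]=F\Big(\frac{H(x)}{2d}+r_{xy}\Big)+O(N^{1-d})\,|\nabla_{xy}V^x| .
\]
Each site has $2d$ neighbours. Using \eqref{rest} once more, we arrive at
\begin{equation}\label{second}
\EE\big[F\ls g_i,\Delta_NV\rs\big]=-\EE\big[F\ls g_i,H\rs\big]+O\big((\EE\,\Theta)^{1/2}+\lambda^{-1/2}\big)+o(1).
\end{equation}

Comparing \eqref{first} with \eqref{second} and using Lemma~\ref{Prop}, we see that
\[
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\Big|\EE\big[F\ls\eta_ig_i-g_i,H\rs\big]-\EE\big[F\ls\eta_i,\lambda G(Hg_i)\rs\big]\Big|=0 .
\]
By Lemma~\ref{Res}(ii), $\ls\eta_i,\lambda G(Hg_i)\rs\to\int P_\lambda(H\ph_i)\,d\rho_i$ as $N\to\infty$. The functions $P_\lambda(H\ph_i)$ are continuous and uniformly bounded, and they converge to $H\ph_i$ in $H^1$ as $\lambda\to\infty$. Since $\rho$ is diffuse, \eqref{qc} and bounded convergence complete the proof.
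\end{proof}

\begin{lemma}[The condensate]\label{Cond}
The pair $(\rho,\ph)$ is almost surely admissible.
\end{lemma}

\begin{proof}
Only the last condition in \eqref{adm} remains to be checked. Let $\mathcal K\subset\RR^{2n}$ be the convex cone generated by the points $(v,v\gamma)$ with $(v,\gamma)\in\Gamma$, where $v\gamma$ is the coordinate-wise product. It is closed, because the generating set is compact and lies in the hyperplane $\sum_iv_i=1$.

Take $(\alpha,\beta)$ in the dual cone of $\mathcal K$, and put $h(k)=\sum_ik_i(\alpha_i+\beta_ig_i(k))$. By the definition of $\Gamma$, there are $\ee_M\to0$ with $h(k)\ge-\ee_M|k|$ for $|k|>M$. For a cylinder function $F\ge0$ and a smooth $H\ge0$, it follows that
\[
\EE\big[F\ls h(\eta),H\rs\big]-\EE\big[F\ls h(\eta)\one_{\{|\eta|\le M\}},H\rs\big]\ge-C\ee_M .
\]
By Lemma~\ref{Prod}, the first expectation converges to
\[
\EE\Big[F\sum_i\Big(\int H(\alpha_i+\beta_i\wt\ph_i)\,d\rho_i+\beta_i\int H\ph_i\,du\Big)\Big].
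\]
By \eqref{weakstar}, Lemma~\ref{Fluid} and \eqref{moments}, the second converges, as $N\to\infty$ and then $M\to\infty$, to the same expression with $R_i(\ph)\,du$ in place of $\rho_i$. Hence
\[
\EE\Big[F\sum_i\int H(\alpha_i+\beta_i\wt\ph_i)\,dm_i\Big]\ge0 .
\]
The sum is a bounded measurable function of $(\rho,\ph)$. Non-negative cylinder functions are dense among the non-negative integrable functions of $(\rho,\ph)$, so the sum is almost surely non-negative. Let $H$ and $(\alpha,\beta)$ run through countable dense sets, and write $v=dm/d|m|$. By the bipolar theorem, almost surely,
\[
(v,v\wt\ph)\in\mathcal K\qquad|m|\text{-a.e.}
\]
At such a point there are finitely many $c_j>0$ and $(v^j,\gamma^j)\in\Gamma$ with
\[
v=\sum_jc_jv^j,\qquad v_i\wt\ph_i=\sum_jc_jv^j_i\gamma^j_i\quad\text{for all }i.
\]
If $v_i>0$, then $\wt\ph_i$ is an average of the $\gamma_i^j$ with weights $c_jv_i^j/v_i$. The arithmetic--geometric mean inequality and \eqref{Tail} give, for every $\psi\in\DD_Z$,
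\[
\wt\ph^{\,v}\ge\prod_j\big((\gamma^j)^{v^j}\big)^{c_j}\ge\prod_j\big(\psi^{v^j}\big)^{c_j}=\psi^v .
\]
Thus $v\in\cN(\wt\ph)$.
\end{proof}

We can now finish the proof of Theorem~\ref{Main}. The law of $\rho$ is $T^{-1}\int_0^TQ(\rho_t\in\cdot)\,dt$. In an admissible pair $\rho$ determines $\ph$. So, by Lemma~\ref{Cond}, $\ph=\ph[\rho]$ almost surely for a Borel map $\ph[\cdot]$. Put $\ph_t=\ph[\rho_t]$. Then, $Q$-almost surely, $(\rho_t,\ph_t)$ is admissible for almost every $t$, and \eqref{energy} follows from Lemma~\ref{Fluid}.

For bounded $h$ and continuous $H$, set $\Xi(\rho)=\int H\,\nu_{\ph[\rho](u)}(h)\,du$. Given $\ee>0$, choose a bounded continuous function $\Xi_\ee$ on $\cM$ with $\EE|\Xi(\rho)-\Xi_\ee(\rho)|\le\ee$. By \eqref{weakstar} and Lemma~\ref{Fluid},
\begin{equation}\label{repl}
\limsup_{N\to\infty}\frac1T\int_0^T\!\int\big|\ls h(\eta),H\rs-\Xi_\ee(\pi^N)\big|\,d\mu_t^N\,dt\le\ee .
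\end{equation}
We apply this with $h=g_i$ and with $\Delta H$ in place of $H$. The integrand in \eqref{mart} can then be replaced by $\Xi_\ee(\pi_s^N)$, and the resulting functional of the path is continuous at continuous paths. Letting $N\to\infty$ and then $\ee\to0$ shows that \eqref{weak} holds $Q$-almost surely for each $H$ and $t$. By separability and continuity, it holds for all $H$ and $t$ simultaneously.\qed

\subsection{Proof of Theorem~\ref{Uniq}}

We use Ole\u{\i}nik's test function \cite[Chapter 5]{Vaz}. Let $\rho,\rho'$ be weak solutions with the same initial value, with fugacities $\ph,\ph'$ and condensates $m,m'$. Put $Y_{t,i}=\int_0^t(\ph_{s,i}-\ph'_{s,i})\,ds$, an absolutely continuous curve in $H^1$. By \eqref{weak}, $(\rho_{t,i}-\rho'_{t,i})(H)=-\int\nabla Y_{t,i}\cdot\nabla H\,du$ for smooth $H$. Take for $H$ mollifications of $\ph_{t,i}-\ph'_{t,i}$ and use \eqref{qc}. For almost every $t$ we obtain
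\begin{equation}\label{ole}
\frac12\frac d{dt}\|\nabla Y_{t,i}\|_{L^2}^2=-\int(\wt\ph_i-\wt\ph_i')\,d(\rho_i-\rho_i').
\end{equation}
The same identity holds for $\sum_iY_{t,i}$, with $|\wt\ph|,|\wt\ph'|,|\rho|,|\rho'|$ on the right.

In case (b), $\wt\ph$ lies in the box, so \eqref{adm} forces $\wt\ph_i=c_i$ $m_i$-almost everywhere. The sum over $i$ of the integrals in \eqref{ole} is therefore
\[
\int(\ph-\ph')\cdot\big(R(\ph)-R(\ph')\big)\,du+\sum_i\int(c_i-\wt\ph_i')\,dm_i+\sum_i\int(c_i-\wt\ph_i)\,dm_i'\ge0 .
\]
Hence $\nabla Y=0$ and $\rho=\rho'$.

In case (a), $\wt\ph$ lies in the simplex, so \eqref{adm} forces $\wt\ph=\hat\ph_c\,dm/d|m|$ $|m|$-almost everywhere. In particular $|\rho|=\hat R(|\ph|)\,du+|m|$, with $|\wt\ph|=\hat\ph_c$ on the condensate. Since $\hat R$ is increasing, the argument of case (b), applied to $\sum_iY_{t,i}$, gives $|\rho|=|\rho'|$. It follows that $|\ph|=|\ph'|$. The formulas for $R$ and $m$ show that $|\wt\ph|>0$ $|\rho|$-almost everywhere and
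\[
d\rho_i=\frac{\wt\ph_i}{|\wt\ph|}\,d|\rho|,\qquad d\rho_i'=\frac{\wt\ph_i'}{|\wt\ph|}\,d|\rho| .
\]
The integral in \eqref{ole} thus equals $\int(\wt\ph_i-\wt\ph_i')^2|\wt\ph|^{-1}d|\rho|\ge0$. Again $\rho=\rho'$.\qed

\subsection{Proof of Corollary~\ref{Cor}}

Conditions \eqref{Tail} and \eqref{M} were verified in Section~\ref{Model}. By Theorems~\ref{Main} and \ref{Uniq}, for each $T$ there is exactly one weak solution, and every limit point is the Dirac mass at it. The solution is continuous in time, so the convergence is uniform on $[0,T]$. The assertion about $h$ follows from \eqref{repl}, because $\Xi_\ee(\pi_t^N)\to\Xi_\ee(\rho_t)$ in probability and $\int_0^T|\Xi_\ee(\rho_t)-\Xi(\rho_t)|\,dt\le\ee T$.\qed

\subsection{Proof of Proposition~\ref{Ex}}

Under $\mu^N[\rho_0,M_N]$ the sites are independent, with bounded means and second moments $O(M_N)$. Hence
\begin{equation}\label{piles}
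\int\Theta_\lambda(|\eta|)\,d\mu^N[\rho_0,M_N]\le\int\ls|\eta|,G|\eta|\rs\,d\mu^N[\rho_0,M_N]\le C\big(\lambda^{-1}+M_NG_0\big).
\end{equation}
Note also that a non-constant smooth $\rho_0\colon\T^d\to\cS$ is not a stationary weak solution, because $\Phi(\rho_0)$ is not harmonic.

(i) Let $\hat g(j)=e^{-\sqrt j}$ if $j$ is a power of $2$, and $\hat g(j)=1+j^{-1/4}$ for all other $j\ge1$. Then $\log\hat g!(j)=\frac43j^{3/4}+O(\sqrt j)$. So $\hat g!(j)^{1/j}\to1$ and $\hat\rho_c<\infty$. Take a non-constant $\rho_0$, and let $M_N$ be the largest power of $2$ not exceeding $\sqrt N$. By \eqref{piles} and Lemma~\ref{Res}(i), the initial distributions are diffuse. The probability that any particle jumps before time $T$ is at most $2dTN^{d+2}e^{-\sqrt{M_N}}$, which tends to zero. The limit is therefore the constant path $\rho_0$, which is not a weak solution.

(ii) The first assertion follows from \eqref{piles} and $G_0\le CN^{-2}$. Let $M_N=\lceil cN^2\rceil$. The expected number of initially occupied sites is at most $CN^{d-2}/c$, and each site emits particles at rate $O(N^2)$. The sum $\sum_x|\eta_t(x)-\eta_0(x)|$ is at most twice the number of jumps out of these sites up to time $t$. So any deterministic limit satisfies
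\begin{equation}\label{slow}
\|\rho_t-\rho_0\|_{TV}\le Ct/c,
\end{equation}
where $C$ depends on $\rho_0$ only through its total mass. Now let $r$ be the weak solution starting from a non-constant smooth $r_0\colon\T^d\to\cS$, and choose $t_0$ with $r_{t_0}\ne r_0$. For an integer $j$, the unique weak solution starting from $\rho_0(u)=r_0(ju)$ is $\rho_t(u)=r_{j^2t}(ju)$. At time $t_0/j^2$ its distance from $\rho_0$ is $\|r_{t_0}-r_0\|_{TV}>0$. For large $j$ this contradicts \eqref{slow}.

(iii) Let $\hat g(j)=1+b/j$ with $b>3$, and let $\ee>0$ be small. Put $g_i(k)=\hat g(k_i)$, except that $g_i(e_i)=(1-\ee)\hat g(1)$. Thus the two species move independently, except that a particle that is alone on its site is slowed down. We have
\[
Z(\psi)=\frac{\hat Z(\psi_1)\hat Z(\psi_2)-\ee}{1-\ee},\qquad R_i(\psi)=\hat R(\psi_i)\,\frac{\hat Z(\psi_1)\hat Z(\psi_2)}{\hat Z(\psi_1)\hat Z(\psi_2)-\ee},
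\]
and $\DD_Z=\DD_R=[0,1]^2$. Since $1/\hat g!(j)$ is of order $j^{-b}$, we have $\hat Z\in C^2([0,1])$, and $\hat R'>0$ on $[0,1]$. As $\ee\to0$, $R$ converges in $C^1([0,1]^2)$ to $(\hat R(\psi_1),\hat R(\psi_2))$. So (b) holds for small $\ee$, and \eqref{box} is clear.

We claim that the compact set $R([0,1]^2)$ is not convex. Let $q(s)=\nu_{(1,s)}(k_2\ge1)=1-Z(1,0)/Z(1,s)$. The formulas above give
\[
R_1(1,s)=R_1(1,0)-\kappa\,q(s),\qquad\kappa=\frac{\ee\hat\rho_c}{\hat Z(1)-\ee}>0 .
\]
The ratio $q(s)/R_2(1,s)$ tends to $1$ as $s\to0$, and it is less than $1$ at $s=1$. Hence, for small $s>0$, the segment from $R(1,0)$ to $R(1,1)$ contains a point $R(1,s)+\delta e_1$ with $\delta>0$. Since $e_1\in\cN((1,s))$ and the decomposition \eqref{decomp} is unique, this point is not in $R([0,1]^2)$. This proves the claim.

The set $\cS$ is open, connected and dense in $R([0,1]^2)$. So there is a smooth $\rho_0\colon\T^d\to\cS$ whose mean $\bar\rho$ has positive distance from $R([0,1]^2)$. Suppose that the solution has no condensate at time $t$. Then $\bar\rho=\int R(\ph_t)\,du$ by conservation of mass. Since $R$ is Lipschitz, Poincar\'e's inequality gives
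\[
0<{\rm dist}\big(\bar\rho,R([0,1]^2)\big)\le\Big|\int R(\ph_t)\,du-R\Big(\int\ph_t\,du\Big)\Big|\le C\|\nabla\ph_t\|_{L^2}.
\]
By \eqref{energy}, the set of such $t\ge0$ has finite measure.\qed

\end{document}
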